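\documentclass[a4paper,11pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Sharp stability results for the L\'evy--Gromov\\ isoperimetric inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
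We find the optimal rate in the stability of the L\'evy--Gromov inequality. In an essentially non-branching $CD(N-1,N)$ probability space with $N\geq 2$, a set of measure $v\leq 1/2$ whose perimeter is at most $1+\delta$ times the spherical value, with $\delta$ small, differs from a metric ball by at most $C(N)v\delta^{1/N}$ in measure. This improves the exponent $N/(N^2+2N-1)$ of Cavalletti, Maggi and Mondino, and $1/N$ cannot be increased, even on smooth closed manifolds. The same estimate holds in $CD(0,N)$ spaces with Euclidean volume growth. Passing from $BV$ to the quadratic theory, we also prove that the spectral gap is at most $N+C(N)\delta$, and that in $RCD(N-1,N)$ spaces the Euclidean rate $\delta^{1/2}$ holds once balls are replaced by superlevel sets of combinations of low eigenfunctions.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we determine how close to a ball a set must be when it almost saturates the L\'evy--Gromov inequality. We work in essentially non-branching $CD(N-1,N)$ spaces $(X,\dist,\m)$ with $\m(X)=1$ and $N\in[2,\infty)$. The basic example is a closed $N$-manifold with ${\rm Ric}\geq N-1$ and normalized volume, and to our knowledge the results are new already in this case.

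The inequality, due to Gromov \cite{Gr} for manifolds and to Cavalletti--Mondino \cite{CM1,CM2} in this generality, reads $P(E)\geq I(\m(E))$, where $I$ is the isoperimetric profile of the round $N$-sphere. Let $v=\m(E)\leq 1/2$, let $r$ be the radius of a spherical cap of normalized volume $v$, and assume that
$$
P(E)\leq(1+\delta)I(v).
$$
In $\R^N$ and in $\mathbf{S}^N$ a set with deficit $\delta$ is at distance $O(\delta^{1/2})$ from a ball \cite{FMP,BDF}. For a general space, a small deficit forces the diameter to be almost $\pi$ \cite{BBG,CM1}. Ambrosio and Honda \cite{AH} proved that $BV$ and Sobolev energies are stable under measured Gromov--Hausdorff (mGH) convergence. They deduced, for $RCD$ spaces, that almost equality for Cheeger's constant is equivalent to almost equality for any other $p$-spectral gap. Their argument is by compactness and gives no rate.

The first rate for the shape of $E$ is due to Cavalletti, Maggi and Mondino \cite{CMM}, who found a point $p$ with
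\begin{equation}\label{eq:CMM}
\m(E\triangle B_r(p))\leq C(N,v)\,\delta^{\frac{N}{N^2+2N-1}}.
\end{equation}
The best exponent was left undetermined, and we know of no later improvement of \eqref{eq:CMM}. Related quantitative results concern Obata's theorem \cite{CMS}, the case $N=\infty$ \cite{MO}, and the law, rather than the shape, of almost extremal functions \cite{FGS,FV}. Our results are the following.

\smallskip\noindent
{\bf Distance from balls.} In Theorem~\ref{thm:ball} we prove that, for $\delta\leq\delta_0(N)$,
\begin{equation}\label{eq:introball}
\m(E\triangle B_r(p))\leq C(N)\,v\,\delta^{1/N}\qquad\text{for some $p\in X$.}
\end{equation}
Besides having a better exponent, this estimate is uniform as $v\to0$. Theorem~\ref{thm:sharp} shows that $1/N$ is optimal among closed manifolds with sectional curvature at least $1$, even if the radius of the ball is left free.

\smallskip\noindent
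{\bf Spectral gap and eigenfunctions.} For $N>2$, then, the Euclidean exponent fails. The reason is that balls are not the right competitors. To find better ones we refer a question on $BV$ functions to the quadratic theory; one constant (Proposition~\ref{prop:cluster}) is made independent of the space by stability under mGH convergence, as in \cite{AH}. We first show (Theorem~\ref{thm:gap}) that the passage from $p=1$ to $p=2$ has a linear rate:
\begin{equation}\label{eq:introgap}
P(F)\geq\bigl(1+c(N)\min\{\lambda_1-N,1\}\bigr)I(\m(F))\qquad\text{for all Borel $F\subset X$.}
\end{equation}
Then, in $RCD(N-1,N)$ spaces, we find a linear combination $u$ of the constant function and the first $\lfloor N\rfloor+1$ nonconstant eigenfunctions such that
\begin{equation}\label{eq:introeig}
\m(E\triangle\{u>0\})\leq C(N,v)\,\delta^{1/2},
\end{equation}
see Theorem~\ref{thm:eig}. On $\mathbf{S}^N$ the sets $\{u>0\}$ are the caps, so the exponent is optimal and we recover that of \cite{BDF}. More generally, the rate $\delta^{1/2}$ holds with balls on every $RCD(N-1,N)$ spherical suspension (Corollary~\ref{cor:susp}).

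\smallskip\noindent
{\bf Nonnegative Ricci curvature.} Estimate \eqref{eq:introball} also holds for the sharp isoperimetric inequality of spaces with nonnegative Ricci curvature and Euclidean volume growth \cite{Br,BK}, with a constant independent of the asymptotic volume ratio. Rigidity and qualitative results for this inequality are in \cite{CMa,APPS}, and rates for convex cones are in \cite{FI}. We know of no earlier rate on general manifolds.

\smallskip
As in \cite{CMM}, we start from the localization method of \cite{Kl,CM1}. It splits $X$ into the rays of a $1$-Lipschitz function $\phi$, and on most rays $E$ is almost an initial segment. The difficulty is to compare the endpoints of these segments on different rays. In \cite{CMM} this is done by locating the ends of long rays, while Mai and Ohta \cite{MO} apply the Poincar\'e inequality of the whole space to $\phi$. Our argument is in the spirit of the latter, but we apply the isoperimetric inequality itself to the sets $E\cap\{\phi>s\}$. The strict concavity of $I$ then aligns the rays with no loss in the exponent.

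\smallskip\noindent
{\bf Organization of the paper.} Section~\ref{sec:2} fixes the notation and recalls the results we use. Section~\ref{sec:3} contains one-dimensional estimates, all linear in the deficit. In Section~\ref{sec:4} we localize and prove the alignment estimate, Theorem~\ref{thm:align}, on which the main estimates rest. Section~\ref{sec:5} proves \eqref{eq:introball}, Section~\ref{sec:6} proves \eqref{eq:introgap} and \eqref{eq:introeig}, and Section~\ref{sec:7} contains the examples. The stability theorems of \cite{AH} are used in the last two sections.

\section{Notation and basic setting}\label{sec:2}

\noindent{\bf Perimeter.} Metric measure spaces are complete and separable, and $\m$ has full support and is finite on bounded sets. We denote by $\lip f$ the slope of $f$ and put $\dist_p=\dist(p,\cdot)$. For $f\in L^1(X,\m)$, $|Df|(X)$ is the infimum of $\liminf_n\int\lip f_n\di\m$ over bounded Lipschitz $f_n\to f$ in $L^1$, and $P(E)=|D\chi_E|(X)$. For $f\geq0$ the coarea formula $|Df|(X)=\int_0^\infty P(\{f>s\})\di s$ holds, see \cite[Section~6]{AH}.

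\smallskip\noindent
{\bf The two settings.} Throughout, $N\in[2,\infty)$ and $X$ is essentially non-branching; this includes the $RCD$ spaces. We treat a spherical and a flat setting together.
\begin{itemize}
\item[(S)] $X$ is $CD(N-1,N)$ with $\m(X)=1$, and $E$ is a Borel set with $v:=\m(E)\in(0,1/2]$. We denote by $h_N$ the probability density proportional to $\sin^{N-1}t$ on $[0,\pi]$, extended by $0$, and put $V(t)=\int_{-\infty}^th_N$.
\item[(F)] $X$ is $CD(0,N)$ with $\theta:=\lim_{R\to\infty}\m(B_R(x))/R^N>0$, and $E$ is a bounded Borel set with $v:=\m(E)>0$. We put $V(t)=\theta t_+^N$.
\end{itemize}
In both cases $I:=V'\circ V^{-1}$ and $r:=V^{-1}(v)$. Every bounded Borel set $F$ satisfies
\begin{equation}\label{eq:iso}
P(F)\geq I(\m(F)),
\end{equation}
see \cite{CM2} for (S) and \cite{BK,CMa} for (F). In Sections~\ref{sec:4}--\ref{sec:6} we assume that
\begin{equation}\label{eq:hyp}
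P(E)\leq(1+\delta)I(v),\qquad 0<\delta\leq\delta_0.
\end{equation}
Unless otherwise stated, the positive constants $c,C,\delta_0,\eps_0$ depend only on $N$ and may change from line to line. We write $a\simeq b$ if $ca\leq b\leq Ca$.

In (S) one has $I'(V(t))=(N-1)\cot t$ and $I''(V(t))=-(N-1)/(h_N(t)\sin^2t)$, while in (F) $I(s)=N\theta^{1/N}s^{1-1/N}$. In both cases $I^{N/(N-1)}$ is concave, $I(v)\simeq v/r$, and for $0<t\leq r$, $0<s\leq v$
\begin{equation}\label{eq:model}
V(t)\geq v\Bigl(\frac tr\Bigr)^N,\qquad V'(t)\simeq\frac vr\Bigl(\frac tr\Bigr)^{N-1},\qquad
0\leq I'(s)\leq\frac{I(s)}s,\qquad -I''(s)\geq c\frac{I(v)}{v^2}.
\end{equation}

\smallskip\noindent
{\bf Comparison geometry.} The space $X$ is proper and geodesic. The Bishop--Gromov inequality \cite{St} gives
\begin{equation}\label{eq:BG}
\m(B_t(x))\geq V(t),\qquad \m(B_{st}(x))\geq s^N\m(B_t(x))\quad(0<s\leq1).
\end{equation}
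We use two further consequences of $CD(0,N)$, proved in \cite{Ra}. The first is the Poincar\'e inequality: for $f$ Lipschitz and $B=B_t(x)$, with $f_B$ the mean of $f$ on $B$,
\begin{equation}\label{eq:PI}
\int_B|f-f_B|\di\m\leq Ct\int_{B_{2t}(x)}\lip f\di\m.
\end{equation}
The second is the measure contraction property. For every ball $B=B_t(p)$ there is a measure on constant speed geodesics $\gamma:[0,1]\to X$ starting at $p$, whose image under $\gamma\mapsto\gamma_s$ equals $\chi_B\m$ for $s=1$ and is at most $s^{-N}\m$ for $s\in(0,1)$.

\smallskip\noindent
{\bf Approximation of $E$.} By truncation, a cut-off and the extraction of a subsequence, we fix Lipschitz functions $f_n:X\to[0,1]$ with equibounded supports, and a measure $\nu$, such that
\begin{equation}\label{eq:nu}
f_n\to\chi_E\ \text{ $\m$-a.e.},\qquad(\lip f_n)\,\m\to\nu\ \text{ weakly},\qquad\nu(X)=P(E).
\end{equation}

\smallskip\noindent
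{\bf Localization.} A $CD(K,N)$ density on an open interval is a positive function $h$ such that $g=h^{1/(N-1)}$ satisfies $g''+\frac{K}{N-1}g\leq0$ in distributions. We extend densities by $0$.

\begin{theorem}[Localization]\label{thm:loc}
Let $X$ be an essentially non-branching $CD(K,N)$ space, and let $f$ be bounded, with bounded support and $\int f\di\m=0$. Then there are a $1$-Lipschitz function $\phi$, a measurable set $\mathcal T$ containing $\m$-almost all of $\{f\neq0\}$, a partition of $\mathcal T$ into geodesics $X_q$ (the rays), and a disintegration $\chi_{\mathcal T}\m=\int\m_q\di\q(q)$ with the following properties for $\q$-a.e.\ $q$. The ray $X_q$ has an arclength parameter $t$ along which $\phi$ decreases with unit speed, $\m_q=h_q(t)\di t$ for a $CD(K,N)$ density $h_q$, and
\begin{equation}\label{eq:balance}
\int f\di\m_q=0,\qquad\int_{\{\phi<s\}}f\di\m_q\leq0\quad\forall s\in\R.
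\end{equation}
\end{theorem}
\begin{proof}
See \cite[Theorem~5.1]{CM1}, and \cite[Section~3]{CM3} for infinite measures. Only the inequality in \eqref{eq:balance} needs a comment. In the construction, $\phi$ is a Kantorovich potential for the $L^1$ transport of $f^+\m$ to $f^-\m$, and the rays are the equivalence classes of the relation $|\phi(x)-\phi(y)|=\dist(x,y)$ on $\mathcal T$. Thus an optimal plan moves almost every point along its ray, in the direction in which $\phi$ decreases. It follows that $f$ has nonpositive integral on the intersection of $\{\phi<s\}$ with any measurable union of rays. We disintegrate this inequality for rational $s$ and conclude by continuity.
\end{proof}

\section{One-dimensional estimates}\label{sec:3}

Let $h$ be an integrable $CD(0,N)$ density on $(0,D)$. We put
$$
H(t):=\int_{-\infty}^th,\qquad S:=H(D),\qquad J:=h\circ H^{-1}\ \text{ on }(0,S).
$$
The derivative of $J^{N/(N-1)}$ is $N(h^{1/(N-1)})'\circ H^{-1}$, so $J^{N/(N-1)}$ and $J$ are concave. For $A\subset(0,D)$ let $P_h(A):=\int_{(0,D)}h\di|D\chi_A|$. When this is finite, $A$ is equivalent to a locally finite union of intervals with disjoint closures, and $P_h(A)$ is the sum of $h$ over their endpoints in $(0,D)$. Given $v\in(0,S/2]$, we write $\tau:=H^{-1}(v)$.

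\begin{lemma}[Almost optimal sets are almost initial segments]\label{lem:seg}
Let $\Lambda:[0,S]\to[0,\infty)$ be continuous and positive in $(0,S)$, with $\Lambda(0)=0$, $\Lambda(S-s)=\Lambda(s)$, $\Lambda^{N/(N-1)}$ concave and $\Lambda\leq J$. If $\int_Ah=v\in(0,S/2]$, then $P_h(A)\geq\Lambda(v)$. Assume also that $P_h(A)\leq(1+\eps)\Lambda(v)$ with $\eps\leq\eps_0$, and that
\begin{equation}\label{eq:orient}
\int_{A\cap(t,D)}h\leq\frac12\int_t^Dh\qquad\forall t\in[0,D].
\end{equation}
Then:
\begin{itemize}
\item[(a)] $\int_{A\triangle(0,\tau)}h\leq Cv\eps$;
\item[(b)] $h(\tau)\leq(1+C\eps)\Lambda(v)$;
\item[(c)] $\chi_A$ has a jump point $t_*\in(0,D)$ with $|t_*-\tau|\leq C\eps v/\Lambda(v)$ and $h(t_*)\geq(1-C\eps)\Lambda(v)$.
\end{itemize}
\end{lemma}
\begin{proof}
By assumption $\Lambda$ is concave and $\Lambda(\lambda s)\geq\lambda^{1-1/N}\Lambda(s)$ for $\lambda\in[0,1]$. If $0\leq x\leq z$ and $x+z\leq S$, concavity gives $\Lambda(x+z)-\Lambda(z)\leq\Lambda(2x)-\Lambda(x)$. Hence
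\begin{equation}\label{eq:subadd}
\Lambda(x)+\Lambda(z)\geq\Lambda(x+z)+\kappa\Lambda(x),\qquad\kappa:=2-2^{1-1/N}>0.
\end{equation}
We may assume $P_h(A)<\infty$. Let $(x_i,y_i)$ be the images under $H$ of the components of $A$. Let $a_i=y_i-x_i$, with $a_1$ the largest, and let $w_i=\min\{x_i,S-y_i\}$. By \eqref{eq:subadd} and the symmetry of $\Lambda$,
$$
P_h(A)\geq\sum_i\bigl(\Lambda(x_i)+\Lambda(S-y_i)\bigr)\geq\sum_i\Lambda(a_i)+\kappa\Lambda(w_1)
\geq\Bigl(\frac v{a_1}\Bigr)^{1/N}\Lambda(v)+\kappa\Lambda(w_1),
$$
where we used $\Lambda(a_i)\geq(a_i/v)(v/a_1)^{1/N}\Lambda(v)$ and $\sum_ia_i=v$. This proves $P_h(A)\geq\Lambda(v)$.

Under the additional assumptions we get $a_1\geq(1-N\eps)v$ and $\kappa\Lambda(w_1)\leq\eps\Lambda(v)$. Since $\Lambda(s)\geq\min\{s/v,1\}\Lambda(v)$ on $[0,S/2]$, it follows that $w_1\leq\eps v/\kappa$. If $w_1=S-y_1$, then \eqref{eq:orient} at $t=H^{-1}(x_1)$ gives $a_1\leq(a_1+w_1)/2$, which is impossible for small $\eps$. Therefore $x_1\leq Cv\eps$ and $|y_1-v|\leq Cv\eps$, and (a) follows.

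A positive concave function on $(0,S)$ varies by a factor of at most $1+C\eps$ between $v\leq S/2$ and $y_1$. Applied to $J$, together with $J(y_1)\leq P_h(A)$, this gives (b). Applied to $\Lambda\leq J$, it gives (c) with $t_*=H^{-1}(y_1)$, because $(H^{-1})'=1/J$.
\end{proof}

The next proof quantifies the classical comparison with a tangent model density, see \cite{Gr,Mi}.

\begin{lemma}[Stability of the spherical density]\label{lem:sph}
Let $h$ be a $CD(N-1,N)$ probability density on $(0,D)$, and let $I$, $v$, $r$ be as in {\rm(S)}. Then $J\geq I$. If $h(\tau)\leq(1+\eps)I(v)$ with $\eps\leq\eps_0$, then $h\leq C$ and
$$
\int_{-\infty}^0|h(\tau+x)-h_N(r+x)|\di x\leq Cv\eps,\qquad
\int_\R|h(\tau+x)-h_N(r+x)|\di x\leq C\eps.
$$
\end{lemma}
\begin{proof}
Fix $t_0\in(0,D)$. Since $D\leq\pi$, the function $g=h^{1/(N-1)}$ lies below a solution of $\bar g''+\bar g=0$ that touches it at $t_0$. Thus there are $M>0$ and $\sigma\in(0,\pi)$ with
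\begin{equation}\label{eq:tangent}
h(t_0+x)\leq Mh_N(\sigma+x)\quad\forall x\in\R,\qquad h(t_0)=Mh_N(\sigma).
\end{equation}
Put $a=MV(\sigma)$ and $b=M-a$. Then $a\geq H(t_0)$, $b\geq1-H(t_0)$ and
$$
h(t_0)=\Phi(a,b),\qquad\Phi(a,b):=(a+b)I\Bigl(\frac a{a+b}\Bigr).
$$
With $s=a/(a+b)$ we have $\partial_a\Phi=I(s)+(1-s)I'(s)$ and $\partial_b\Phi=I(s)-sI'(s)$. Both are positive by the strict concavity of $I$, so $h(t_0)\geq I(H(t_0))$, that is, $J\geq I$.

Now let $t_0=\tau$. The behaviour of $I$ and $I'$ at $0$ shows that $\partial_a\Phi\geq cs^{-1/N}$ and $\partial_b\Phi\geq cs^{1-1/N}$ for $s\in(0,2/3]$. On the rectangle $[v,2v]\times[1-v,2-v]$ one has $s\simeq v$ and $s\leq2/3$. Hence, by monotonicity,
$$
\eps I(v)\geq\Phi(a,b)-\Phi(v,1-v)\geq cI(v)\Bigl(\min\Bigl\{\frac av-1,1\Bigr\}+\min\{b-1+v,1\}\Bigr).
$$
For small $\eps$ we obtain $0\leq a-v\leq Cv\eps$ and $0\leq M-1\leq C\eps$. In particular $h\leq C$ and $|V(\sigma)-v|\leq Cv\eps$, whence $|\sigma-r|\leq Cr\eps$.

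By \eqref{eq:tangent}, the $L^1$ distance between $h(\tau+\cdot)$ and $Mh_N(\sigma+\cdot)$ equals $a-v$ on $(-\infty,0)$ and $M-1$ on $\R$. Replacing $M$ by $1$ and $\sigma$ by $r$ costs at most $Cv\eps$ on $(-\infty,0)$, because the variation of $h_N$ on $(-\infty,2r)$ is at most $Cv/r$. On $\R$ it costs at most $C\eps$.
\end{proof}

\begin{lemma}[Stability of the flat density]\label{lem:flat}
Let $I$, $v$, $r$ be as in {\rm(F)} and let $0<\eps\leq\eps'\leq\eps_0$. Assume that $S\geq4v$ and $S^{1/N}-(2v)^{1/N}\geq(1-\eps)\theta^{1/N}D$. Then
$$
J(s)\geq(1-\eps)I(\min\{s,S-s,2v\})\qquad\forall s\in(0,S).
$$
If also $h(\tau)\leq(1+\eps')I(v)$, then $|H(\tau-x)-V(r-x)|\leq Cv\eps'$ for all $x\geq0$.
\end{lemma}
\begin{proof}
Let $s\leq2v$. The concavity of $J^{N/(N-1)}$ gives $J(s')\leq J(s)(s'/s)^{1-1/N}$ for $s'\geq s$, so
$$
D\geq\int_s^S\frac{\di s'}{J(s')}\geq\frac{Ns^{1-1/N}}{J(s)}\bigl(S^{1/N}-s^{1/N}\bigr).
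$$
Thus $J(s)\geq(1-\eps)I(s)$. The same bound holds for $J(S-s)$, and concavity takes care of $[2v,S-2v]$.

Next, $J^{N/(N-1)}$ is concave and $I^{N/(N-1)}$ is linear. Extrapolating from the upper bound at $v$ and the lower bound at $2v$, we find
$$
(1-\eps)I(s)\leq J(s)\leq I(s+Cv\eps')\qquad\forall s\in(0,v].
$$
For $x\in[0,\tau]$ and $s=H(\tau-x)$ we have $x=\int_s^v1/J$. Since $1/I=(V^{-1})'$,
$$
r-V^{-1}(s+Cv\eps')\leq x\leq\frac{r-V^{-1}(s)}{1-\eps}.
$$
Hence $V(r-x)-Cv\eps'\leq s\leq V(r-(1-\eps)x)\leq V(r-x)+Cv\eps$. For $x>\tau$ the claim follows from the case $x=\tau$ by monotonicity.
\end{proof}

\section{Localization and alignment of the rays}\label{sec:4}

From now on \eqref{eq:hyp} is in force. We put
$$
\mu(x):=V(r-x_+),\qquad x\in\R.
$$
This is the measure of the part of the model ball that lies at depth greater than $x$. The next proposition condenses the localization into one probability measure on $\R$, the law of the level of $\phi$ at which the rays leave $E$.

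\begin{proposition}\label{prop:beta}
In both settings there are a $1$-Lipschitz function $\phi$ and a probability measure $\beta$ on $\R$, with median $0$, such that:
\begin{itemize}
\item[(a)] for all $s\in\R$,
$$
\Bigl|\m(E\cap\{\phi>s\})-\int\mu(s-b)\di\beta(b)\Bigr|\leq Cv\delta;
$$
\item[(b)] for all $(4/r)$-Lipschitz functions $\psi:\R\to[0,1]$,
$$
\int\psi(\phi)\di\nu\leq I(v)\Bigl(\int\psi\di\beta+C\delta\Bigr);
$$
\item[(c)] in setting {\rm(S)}, for all bounded Borel functions $G:\R\to\R$,
$$
\Bigl|\int G(r-\phi)\di\m-\iint G(x-b)h_N(x)\di x\di\beta(b)\Bigr|\leq C\delta\sup|G|.
$$
\end{itemize}
\end{proposition}
\begin{proof}
{\it The rays in} (S). We apply Theorem~\ref{thm:loc} to $f=\chi_E-v$ and normalize $\q$ and the $\m_q$ to be probability measures. Then $\m_q(E)=v$. By Lemma~\ref{lem:sph}, we can take $\Lambda=I$ in Lemma~\ref{lem:seg}.

{\it The rays in} (F). As in \cite{CMa}, we transport $E$ onto a large ball. Let $E\subset B_{R_0}(o)$, let $B=B_R(o)$ with $R$ large, and take $f=\chi_E-v\chi_B/\m(B)$. We discard the rays with $\m_q(B)=0$, and rescale $\m_q$ and $\q$ by reciprocal factors so that $\m_q(B)=\m(B)$. We then cut each ray down to the smallest interval that carries $\chi_B\m_q$. Now $\q$ is a probability measure, $\m_q(E)=v$, and $\m_q$ has total mass at least $\theta R^N$. By \eqref{eq:balance} every initial segment of a shortened ray meets $E$, so its length is at most $R+R_0$. For large $R$, Lemma~\ref{lem:flat} therefore applies to all rays with $\eps=\delta$, and its lower bound for $J$ can be taken as $\Lambda$ in Lemma~\ref{lem:seg}. In this case $\Lambda(v)=(1-\delta)I(v)$.

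{\it The deficits of the rays.} In both settings $\int\m_q\di\q\leq\m$, with equality on $E$. We identify each ray with an interval $(0,D_q)$ and denote by $E_q$ the trace of $E$. Condition \eqref{eq:orient} holds for $E_q$, by \eqref{eq:balance}. For a.e.\ $q$ we have $f_n\to\chi_E$ $\m_q$-a.e., so lower semicontinuity in one dimension gives
\begin{equation}\label{eq:lsc}
\liminf_{n\to\infty}\int\zeta\lip f_n\di\m_q\geq\int_{(0,D_q)}\zeta h_q\di|D\chi_{E_q}|
\qquad\text{for all continuous $\zeta\geq0$.}
\end{equation}
Define
$$
\eps_q:=\delta-1+\frac1{\Lambda(v)}\liminf_{n\to\infty}\int\lip f_n\di\m_q.
$$
Then $P_{h_q}(E_q)\leq(1+\eps_q)\Lambda(v)$, and $\eps_q\geq\delta$ by Lemma~\ref{lem:seg}. Fatou's lemma and \eqref{eq:hyp} give
\begin{equation}\label{eq:epsq}
\int\eps_q\di\q\leq C\delta.
\end{equation}
Let $\tau_q=H_q^{-1}(v)$ and let $b_q$ be the value of $\phi$ at $\tau_q$, so that $\phi=b_q-(t-\tau_q)$ on $X_q$. Let $\beta$ be the law of $b_q$ under $\q$. Adding a constant to $\phi$, we make $0$ a median of $\beta$.

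{\it Conclusion.} Suppose that $\eps_q$ is below a small threshold $\eps_1(N)$. By Lemma~\ref{lem:seg}(b), Lemma~\ref{lem:sph} or Lemma~\ref{lem:flat} applies with deficit $C\eps_q$. Together with Lemma~\ref{lem:seg}(a), this gives
$$
\bigl|\m_q(E\cap\{\phi>s\})-\mu(s-b_q)\bigr|\leq Cv\eps_q.
$$
Moreover, Lemma~\ref{lem:seg}(c) and \eqref{eq:lsc} give
$$
\liminf_{n\to\infty}\int(1-\psi(\phi))\lip f_n\di\m_q\geq I(v)\bigl(1-\psi(b_q)-C\eps_q\bigr).
$$
After enlarging $C$, both inequalities hold trivially when $\eps_q>\eps_1$. Integrating the first gives (a). Integrating the second and using Fatou's lemma gives
$$
\int(1-\psi(\phi))\di\nu\geq I(v)\Bigl(1-\int\psi\di\beta-C\delta\Bigr),
$$
and subtracting this from $\nu(X)\leq(1+\delta)I(v)$ gives (b). Finally, $r-\phi=x-b_q$ on $X_q$, where $x=r+t-\tau_q$. So (c) follows in the same way from the last estimate of Lemma~\ref{lem:sph}.
\end{proof}

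\begin{theorem}[Alignment of the rays]\label{thm:align}
The measure $\beta$ satisfies
\begin{equation}\label{eq:align}
\int\min\Bigl\{\frac{|b|}r,1\Bigr\}^2\di\beta(b)\leq C\delta.
\end{equation}
\end{theorem}
\begin{proof}
Let $\psi_0$ be equal to $0$ on $(-\infty,r/4]$, equal to $1$ on $[r/2,\infty)$, and affine in between. Put $E_s=E\cap\{\phi>s\}$. We estimate the total variation of $\chi_E\psi_0(\phi)$ from below by the coarea formula and \eqref{eq:iso}, and from above by means of the approximating functions $f_n\psi_0(\phi)$. This gives
\begin{equation}\label{eq:twoways}
\frac4r\int_{r/4}^{r/2}I(\m(E_s))\di s\leq\int\psi_0(\phi)\di\nu+\frac4r\,\m\bigl(E\cap\{r/4\leq\phi\leq r/2\}\bigr).
\end{equation}
By Proposition~\ref{prop:beta}(a),(b), the continuity of $\mu$ and $v/r\simeq I(v)$, the right hand side is at most
$$
\int\Bigl[I(v)\psi_0(b)+\frac4r\bigl(\mu(r/4-b)-\mu(r/2-b)\bigr)\Bigr]\di\beta(b)+C\delta I(v).
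$$
The function $I(\mu(s-b))$ equals $I(v)$ for $s<b$ and $-\partial_s\mu(s-b)$ for $s>b$. Hence the square bracket is exactly $\frac4r\int_{r/4}^{r/2}I(\mu(s-b))\di s$.

Let $\bar\mu(s)=\int\mu(s-b)\di\beta(b)$. Since $\beta([0,\infty))\geq1/2$, for $s\in[r/4,r/2]$ we have $cv\leq V(r/2)/2\leq\bar\mu(s)\leq v$. Proposition~\ref{prop:beta}(a) and \eqref{eq:model} then give $I(\m(E_s))\geq I(\bar\mu(s))-C\delta I(v)$. So \eqref{eq:twoways} provides some $s\in[r/4,r/2]$ with
$$
I(\bar\mu(s))-\int I(\mu(s-b))\di\beta(b)\leq C\delta I(v).
$$
The left hand side is the gap in Jensen's inequality. By the bound on $I''$ in \eqref{eq:model}, the function $Z(b)=\mu(s-b)$ has variance at most $Cv^2\delta$ under $\beta$.

The function $Z$ is nondecreasing, so $Z(0)$ is a median of $Z$. A median is within one standard deviation of the mean, and therefore $\int|Z-Z(0)|^2\di\beta\leq Cv^2\delta$. Finally $Z'\geq cv/r$ on $(-r/4,r/4)$, so that $|Z(b)-Z(0)|\geq cv\min\{|b|/r,1\}$ for all $b$.
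\end{proof}

\section{Distance from balls}\label{sec:5}

\begin{theorem}[Sharp stability with respect to balls]\label{thm:ball}
There exist $\delta_0,C>0$, depending only on $N$, with the following property. In either of the settings {\rm(S)} and {\rm(F)}, if $P(E)\leq(1+\delta)I(v)$ with $0<\delta\leq\delta_0$, then there is $p\in X$ such that
\begin{equation}\label{eq:ball}
\m(E\triangle B_r(p))\leq Cv\delta^{1/N}.
\end{equation}
In setting {\rm(S)} there is also $p'\in X$ with $\dist(p,p')\geq\pi-C\delta^{1/N}$ and
\begin{equation}\label{eq:antiball}
\m\bigl((X\setminus E)\triangle B_{\pi-r}(p')\bigr)\leq C\delta^{1/N}.
\end{equation}
\end{theorem}

Estimate \eqref{eq:antiball} covers the sets of measure larger than $1/2$. If the constant is allowed to depend on $v$, as in \eqref{eq:CMM}, the restriction $\delta\leq\delta_0$ is immaterial.

\begin{proof}
Let $\eps=L\delta^{1/N}$, where $L=L(N)\geq1$ will be chosen large and then $\delta_0$ so small that $\eps\leq1/4$.

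{\it Step 1: choice of the center.} Let $T=E\cap\{\phi>(1-\eps)r\}$. Proposition~\ref{prop:beta}(a), $\beta([0,\infty))\geq1/2$ and \eqref{eq:model} give
\begin{equation}\label{eq:T}
\m(T)\geq\tfrac12V(\eps r)-Cv\delta\geq(L^N/2-C)v\delta.
\end{equation}
On the other hand, Proposition~\ref{prop:beta}(b) with $\psi=\psi_0$ and \eqref{eq:align} give
\begin{equation}\label{eq:deep}
r\,\nu(\{\phi\geq r/2\})\leq Cv\delta.
\end{equation}
Take a maximal $(r/8)$-separated family of points $p_j\in T$. The balls $B_j=B_{r/8}(p_j)$ cover $T$. The closed balls $\hat B_j=\overline B_{r/4}(p_j)$ lie in $\{\phi\geq r/2\}$, and their overlap is bounded by $C$ because of \eqref{eq:BG}. Applying \eqref{eq:PI} to $f_n$ and letting $n\to\infty$, we get
$$
\min\{\m(B_j\cap E),\m(B_j\setminus E)\}\leq Cr\,\nu(\hat B_j).
$$
If the minimum were $\m(B_j\cap E)$ for every $j$, summation and \eqref{eq:deep} would give $\m(T)\leq Cv\delta$, with $C$ independent of $L$. For large $L$ this contradicts \eqref{eq:T}. Hence some $p=p_j$ satisfies
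\begin{equation}\label{eq:center}
\phi(p)>r':=(1-\eps)r,\qquad\m(B_{r/8}(p)\setminus E)\leq Cv\delta.
\end{equation}

{\it Step 2: the ball $B=B_{r'}(p)$ is almost contained in $E$.} Let $g\geq0$ be Lipschitz. Along a geodesic $\gamma$ from $p$ to a point of $B$ we have
$$
g(\gamma_1)\leq g(\gamma_{1/8})+r'\int_{1/8}^1\lip g(\gamma_s)\di s,\qquad\gamma_s\in B_{sr'}(p).
$$
Integrating this by means of the measure contraction property, we find
$$
\int_Bg\di\m\leq8^N\int_{B_{r/8}(p)}g\di\m+8^N\int(r'-\dist_p)_+\lip g\di\m.
$$
We take $g=1-f_n$. Since $\phi$ is $1$-Lipschitz and $\phi(p)>r'$, we have $(r'-\dist_p)_+\leq r\psi_1(\phi)$, where $\psi_1(x)=\min\{x_+/r,1\}$. Letting $n\to\infty$, and using \eqref{eq:center}, Proposition~\ref{prop:beta}(b) and \eqref{eq:align}, we obtain
$$
\m(B\setminus E)\leq Cv\delta+Cv\int\psi_1\di\beta\leq Cv\sqrt\delta.
$$

{\it Step 3: conclusion.} As $N\geq2$, we have $\sqrt\delta\leq\eps$. By \eqref{eq:BG}, $\m(B)\geq V(r')\geq(1-N\eps)v$. Together with Step 2 and $\m(E)=v$, this gives $\m(E\triangle B)\leq Cv\eps$. In particular $\m(B)\leq Cv$, and \eqref{eq:BG} yields $\m(B_r(p)\setminus B)\leq Cv\eps$. This proves \eqref{eq:ball}.

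In setting (S), Proposition~\ref{prop:beta}(c) and $\beta((-\infty,0])\geq1/2$ give
$$
\m(\{r-\phi>\pi-\eps\})\geq\tfrac12V(\eps)-C\delta>0,
$$
provided $L$ is large. Let $p'$ be a point of this set. Since $r-\phi(p)<\eps r\leq2\eps$, we have $\dist(p,p')\geq\pi-3\eps$. So $B'=B_{\pi-r-3\eps}(p')$ is contained in $X\setminus B_r(p)$. By \eqref{eq:BG},
$$
\m(B')\geq1-v-C\eps,\qquad\m(X\setminus B_r(p))\leq1-v,\qquad\m(B_{\pi-r}(p')\setminus B')\leq C\eps.
$$
These three bounds and \eqref{eq:ball} give \eqref{eq:antiball}.
\end{proof}

\section{Spectral stability results}\label{sec:6}

Throughout this section we are in setting (S). We denote by $\lambda_1$ the infimum of $\int(\lip f)^2\di\m/\Var_\m(f)$ over nonconstant Lipschitz functions. We also put
$$
\rho:=r-\phi,\qquad w:=\cos\rho.
$$

\begin{theorem}[From the isoperimetric deficit to the spectral gap]\label{thm:gap}
Under \eqref{eq:hyp} one has
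\begin{equation}\label{eq:w}
\int(\lip w)^2\di\m-N\Var_\m(w)\leq C\delta,\qquad\Bigl|\Var_\m(w)-\frac1{N+1}\Bigr|\leq C\delta.
\end{equation}
Consequently $\lambda_1\leq N+C\delta$, and \eqref{eq:introgap} holds in every essentially non-branching $CD(N-1,N)$ probability space.
\end{theorem}
\begin{proof}
A direct computation gives
$$
\int\cos^2(x-b)h_N(x)\di x=\frac{1+(N-1)\sin^2b}{N+1},\qquad
\Bigl|\int\cos(x-b)h_N(x)\di x\Bigr|\leq|\sin b|.
$$
Since $r\leq\pi/2$, \eqref{eq:align} implies $\int\sin^2b\di\beta\leq C\delta$. Hence Proposition~\ref{prop:beta}(c) gives
$$
\Bigl|\int w^2\di\m-\frac1{N+1}\Bigr|\leq C\delta,\qquad\Bigl(\int w\di\m\Bigr)^2\leq C\delta.
$$
As $(\lip w)^2\leq\sin^2\rho=1-w^2$, we get \eqref{eq:w}, and with it $\lambda_1\leq N+C\delta$. Applied to $F$ or to its complement, this proves \eqref{eq:introgap} when $P(F)\leq(1+\delta_0)I(\m(F))$. Otherwise \eqref{eq:introgap} holds as soon as $c(N)\leq\delta_0$.
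\end{proof}

In particular, Cheeger's constant exceeds its spherical value by at least $c\min\{\lambda_1-N,1\}$. This gives a rate for the implication from $p=1$ to $p=2$ in \cite[Corollary~11.6]{AH}. Round spheres of radius less than $1$ show that the linear rate is optimal.

In the rest of the section $X$ is an $RCD(N-1,N)$ space. Its Laplacian has eigenvalues $0=\lambda_0<N\leq\lambda_1\leq\lambda_2\leq\cdots$, with an orthonormal basis of Lipschitz eigenfunctions $e_0,e_1,\ldots$ We use Obata's theorem in the following form \cite{Ke} (see also \cite{CMS}): $\lambda_1=N$ if and only if $X$ is a spherical suspension, and every eigenfunction with eigenvalue $N$ and unit $L^2$ norm equals $\sqrt{N+1}\cos\dist_p$ for some $p\in X$. We call such points $p$ poles.

\begin{proposition}[A uniform gap after the first cluster]\label{prop:cluster}
There is $\eta=\eta(N)>0$ such that $\lambda_{\lfloor N\rfloor+2}\geq N+\eta$ in every $RCD(N-1,N)$ probability space which is not a point.
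\end{proposition}
\begin{proof}
Let $\ell=\lfloor N\rfloor+2$ and suppose that $\lambda_\ell(X_i)\to N$ along a sequence of such spaces. We argue as in \cite[Section~11]{AH}. A subsequence converges in the mGH sense to an $RCD(N-1,N)$ probability space $X$. The eigenfunctions $e_1,\ldots,e_\ell$ of $X_i$ are bounded in $H^{1,2}$, so along a further subsequence they converge $L^2$-strongly, by the compactness theorem of \cite{GMS} (see \cite[Theorem~7.4]{AH}). By \cite[Proposition~3.3(d) and Corollary~5.5(a)]{AH}, the limits $u_1,\ldots,u_\ell$ are orthonormal and satisfy $-\Delta u_j=Nu_j$. In particular $X$ is not a point.

Obata's theorem gives $|\sum_ja_ju_j|\leq\sqrt{N+1}$ for every unit vector $a\in\R^\ell$, that is, $\sum_ju_j^2\leq N+1$. Integrating, we get $\ell\leq N+1$, a contradiction.
\end{proof}

\begin{theorem}[Sharp stability with respect to eigenfunctions]\label{thm:eig}
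Let $X$ be an $RCD(N-1,N)$ probability space, let $\m(E)=v\in(0,1/2]$, and let $P(E)\leq(1+\delta)I(v)$ with $\delta>0$. For every $k$ with $\lambda_{k+1}>N$ there is $u\in{\rm span}\{e_0,\ldots,e_k\}$ such that
\begin{equation}\label{eq:eig}
\m(E\triangle\{u>0\})\leq C(N,v)\Bigl(\frac{\lambda_{k+1}}{\lambda_{k+1}-N}\,\delta\Bigr)^{1/2}.
\end{equation}
For $k=\lfloor N\rfloor+1$ the right hand side is at most $C(N,v)\delta^{1/2}$.
\end{theorem}
\begin{proof}
The last assertion follows from Proposition~\ref{prop:cluster}. In this proof constants may depend also on $v$, so we can assume $\delta\leq\delta_0$. Write $w=\sum_ja_je_j$. By \eqref{eq:w}, $\sum_{j\geq1}(\lambda_j-N)a_j^2\leq C\delta$, and all terms of the sum are nonnegative. Put
$$
z:=\sum_{j>k}a_je_j,\qquad u:=w-z-\cos r\in{\rm span}\{e_0,\ldots,e_k\}.
$$
The function $z$ is Lipschitz, and its slope agrees a.e.\ with its minimal relaxed slope \cite{Ch}. Hence
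\begin{equation}\label{eq:z}
\int\bigl(z^2+(\lip z)^2\bigr)\di\m=\sum_{j>k}(1+\lambda_j)a_j^2\leq C\frac{\lambda_{k+1}}{\lambda_{k+1}-N}\,\delta.
\end{equation}

We return to the rays in the proof of Proposition~\ref{prop:beta}. Call $q$ regular if $|b_q|\leq r/8$ and $\eps_q\leq\eps_2$, where $\eps_2=\eps_2(N,v)$ is small. By \eqref{eq:epsq} and \eqref{eq:align}, the other rays have $\q$-measure at most $C\delta$.

We parametrize a regular ray by $\rho$. By Lemma~\ref{lem:sph}, its density is bounded by $C$ and is within $C\eps_q$ in $L^1$ of $h_N(\rho+b_q)$, which is at least $c$ on $[r/4,7r/4]$. If $\eps_2$ is small, the density is therefore at least $c/2$ at some point of $[r/4,r/2]$ and at some point of $[3r/2,7r/4]$. By log-concavity it is at least $c/2$ on $K=[r/2,3r/2]$. It follows that
$$
\max_K|z|\leq CZ_q,\qquad Z_q:=\int(|z|+\lip z)\di\m_q.
$$
The part of the ray where $\rho\notin[-r/2,\pi+r/2]$ has measure at most $C\eps_q$. On the remaining part, $w-\cos r$ has the sign of $r-\rho$ and modulus at least $c|r-\rho|$. There, every point of $\{\rho<r\}\triangle\{u>0\}$ satisfies $c|r-\rho|\leq|z|$. The points of $K$ with this property have measure at most $CZ_q$, by the bound on $\max_K|z|$. Those outside $K$ have measure at most $CZ_q$, by Markov's inequality.

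Finally, $\{t<\tau_q\}=\{\rho<r-b_q\}$, so Lemma~\ref{lem:seg}(a) gives $\m_q(E\triangle\{\rho<r\})\leq C(\eps_q+|b_q|)$. Altogether,
$$
\m_q(E\triangle\{u>0\})\leq C(\eps_q+|b_q|+Z_q)
$$
on every regular ray. We integrate in $q$ and use \eqref{eq:epsq}, \eqref{eq:align} and \eqref{eq:z}.
\end{proof}

\begin{corollary}[Spherical suspensions]\label{cor:susp}
In the situation of Theorem~\ref{thm:eig}, assume that $X$ is a spherical suspension, and let $\lambda_*$ be its smallest eigenvalue larger than $N$. Then there is a pole $p$ such that
$$
\m(E\triangle B_r(p))\leq C(N,v)\Bigl(\frac{\lambda_*}{\lambda_*-N}\,\delta\Bigr)^{1/2}.
$$
\end{corollary}
\begin{proof}
Let $k$ be the multiplicity of the eigenvalue $N$. By Obata's theorem, the function $u$ in \eqref{eq:eig} has the form $a+b\cos\dist_p$, with $p$ a pole and $b\geq0$. So $\{u>0\}$ coincides, up to a null set, with $B_s(p)$ for some $s\in[0,\pi]$. Also $-\cos\dist_p=\cos\dist_{p'}$ for another pole $p'$, that is, $\dist_p+\dist_{p'}=\pi$. Applying \eqref{eq:BG} at $p$ and at $p'$ gives $\m(B_t(p))=V(t)$ for all $t$. Hence $\m(B_s(p)\triangle B_r(p))=|V(s)-v|\leq\m(E\triangle B_s(p))$, and the claim follows.
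\end{proof}

\section{Optimality of the exponent $1/N$}\label{sec:7}

\begin{remark}
For the radius $r$ and any real $N\geq2$, one-dimensional examples suffice. In (S) take $X=[\eps,\pi-\eps]$ with the normalized measure $h_N\di t$, and in (F) take $X=[\eps,\infty)$ with $t^{N-1}\di t$. For fixed $v$, the initial segment of measure $v$ has deficit $O(\eps^N)$, while every ball of radius $r$ has measure at least $v+c(N,v)\eps$.
\end{remark}

The next result shows that neither smoothness nor a better choice of the radius helps.

\begin{theorem}\label{thm:sharp}
Let $N\geq2$ be an integer. For every small $\eps>0$ there are a smooth closed $N$-manifold with sectional curvature at least $1$ and a set $E$ in it such that, with $\m$ the normalized volume,
$$
|\m(E)-\tfrac14|\leq\eps,\qquad P(E)\leq(1+C\eps^N)I(\m(E)),\qquad
\m(E\triangle B)\geq c\eps\quad\text{for every ball $B$.}
$$
\end{theorem}
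\begin{proof}
{\it Step 1: a convex subset of the sphere.} We write the points of $\mathbf{S}^N$ as $x=(x_0,x')=(\cos t,\xi\sin t)$, with $\xi\in\mathbf{S}^{N-1}$. Let
$$
W_0=\{x_1,\ldots,x_N\geq0\},\qquad W_\eps=W_0\cap\{x_1+\cdots+x_N\geq\eps|x_0|\}.
$$
The set $W_\eps$ is compact, convex and contained in an open hemisphere. Its points satisfy $|x'|\geq c\eps$, whereas $W_0\setminus W_\eps\subset\{|x'|<\eps\}$ has volume at most $C\eps^N$. We endow $W_\eps$ with its normalized volume, and choose $r_\eps$ so that $E_\eps=\{t<r_\eps\}$ has measure $1/4$. The law of $t$ on $W_0$ is $h_N\di t$. Therefore $|V(r_\eps)-1/4|\leq C\eps^N$ and $P(E_\eps)\leq(1+C\eps^N)I(1/4)$.

Up to a null set, a ball of $W_\eps$ centered at $p=(p_0,p')$ has the form $\{\ell>0\}$, where $\ell(x)=x\cdot p-\cos s$ is $1$-Lipschitz. Let $\ell_\xi=a+(p'\cdot\xi)\sin r_\eps$ be the value of $\ell$ at $t=r_\eps$ on the meridian with direction $\xi$; here $a$ does not depend on $\xi$. On this meridian $\ell$ keeps its sign for $|t-r_\eps|<|\ell_\xi|$, while $\chi_{E_\eps}$ jumps at $r_\eps$. So the symmetric difference contains an interval of length $\min\{|\ell_\xi|,r_\eps/2\}\geq c|\ell_\xi|$ with an endpoint at $r_\eps$.

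The functions $1,\xi_1,\ldots,\xi_N$ are linearly independent on the positive orthant $\Theta$ of $\mathbf{S}^{N-1}$. Hence
$$
\m(E_\eps\triangle\{\ell>0\})\geq c\int_\Theta|\ell_\xi|\di\xi\geq c|p'|\geq c\eps.
$$

{\it Step 2: doubling.} Let $Y$ be the double of $W_\eps$ along its boundary, with normalized volume, and let $\tilde E$ be the double of $E_\eps$. Then $\tilde E$ has measure $1/4$ and satisfies the same perimeter bound. A ball of $Y$ meets the copy of $W_\eps$ containing its center in a ball of $W_\eps$. So $\m(\tilde E\triangle B)\geq c\eps$ for every ball $B$ of $Y$.

{\it Step 3: smoothing.} The space $Y$ is an mGH limit of smooth convex hypersurfaces $M_j\subset\mathbf{S}^{N+1}$, which have sectional curvature at least $1$ by the Gauss equation. To see this, use the central projection of a hemisphere of $\mathbf{S}^{N+1}$ onto $\R^N\times\R$. It preserves convexity and maps $W_\eps$ to a polytope in $\R^N\times\{0\}$. Take smooth strictly concave functions $g_j$ such that the smooth bodies $\{g_j\geq0\}$ converge to this polytope, and let $M_j=\{(x,y):y^2=\eta_j^2g_j(x)\}$. For fixed $j$, distances and volume converge to those of the double of $\{g_j\geq0\}$ as $\eta_j\to0$. It is therefore enough to let $\eta_j\to0$ sufficiently fast.

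By the $\Gamma$-convergence of total variations \cite[Theorem~8.1]{AH}, there are functions $u_j\in BV(M_j)$ converging $L^1$-strongly to $\chi_{\tilde E}$, with $|Du_j|(M_j)\to P(\tilde E)$. By truncation and the coarea formula, suitable superlevel sets $F_j$ of $u_j$ converge $L^1$-strongly to $\tilde E$ and satisfy $\limsup_jP(F_j)\leq P(\tilde E)$. Any sequence of balls of $M_j$ has a subsequence converging $L^1$-strongly to a ball of $Y$, possibly empty, because spheres are negligible. So the lower bound of Step 2 holds for $F_j$ when $j$ is large, with $c/2$ in place of $c$. We take $E=F_j$ for such a $j$.
\end{proof}

\end{document}
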